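# $L^2$ curvature bounds under a Morrey condition on the Ricci tensor: Einstein–Dirac manifolds and Ricci flows in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an a priori $L^2$ curvature bound for noncollapsed closed manifolds whose Ricci tensor satisfies a subcritical $L^2$ Morrey bound. Limits of such manifolds are regular outside a closed set of locally finite codimension-four measure. As a consequence, noncollapsed solutions of the Einstein–Dirac equations subconverge smoothly outside such a set, in every dimension and with no curvature hypothesis. We also obtain the $L^2$ curvature bound for Ricci flows with bounded scalar curvature in every dimension; it was known up to dimension seven.

## 1. Introduction

Throughout, $M$ is a closed connected manifold of dimension $n\ge3$. We write $|U|$ for volume and $\operatorname{avg}_U$ for the average over $U$.

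The Einstein–Dirac equations [KF] for a metric $g$ and a spinor $\psi$, with parameter $\lambda>0$, are
$$
\mathrm{Ric}-\tfrac R2 g=T,\qquad D\psi=\lambda\psi,\qquad T(X,Y)=-\tfrac14\langle X\cdot\nabla_Y\psi+Y\cdot\nabla_X\psi,\psi\rangle. \tag{ED}
$$
The energy of a solution is $\int_M R$.

### Known results

* Maalaoui and Martino [MM] proved compactness for (ED) when $n=3$, and compactness up to bubbling when $n=4$. They fix the energy, bound the diameter, and assume in addition that $\Delta R\le KR$. The last hypothesis gives a pointwise Ricci bound.
* For noncollapsed manifolds with bounded Ricci curvature, Cheeger and Naber [CN] proved that singularities have codimension four. Jiang and Naber [JN] proved the $L^2$ curvature bound and the finiteness of the $(n-4)$-measure of the singular set. See also [CJN].
* Carron, Mondello and Tewodrose [CMT1–3] extended Cheeger–Colding theory to Kato bounds on the negative part of Ricci, with singular sets of codimension two.
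* Huang and Zhang [HZ] proved the $L^2$ bound when $\mathrm{Ric}\in L^p$, $p>n/2$. They assume both the codimension-four property and pointwise curvature estimates on almost Euclidean balls.
* For Ricci flows with bounded scalar curvature, the $L^2$ bound is due to Bamler–Zhang [BZ] and Simon [Si] when $n=4$. Bamler [Ba] proved $L^{2-\varepsilon}$ bounds for all $n$. Huang and Zhang [HZ] proved the $L^2$ bound for $n\le7$ and asked whether it holds for all $n$.

For both (ED) and these flows, $|\mathrm{Ric}|$ is bounded by the inverse of a regularity scale. In general that inverse is no better than weak $L^4$, so the condition $p>n/2$ is out of reach when $n\ge8$. A Morrey condition has no such restriction.

### New results

Fix $\alpha\in(0,1)$ and $\Lambda<\infty$, and consider the condition
$$
r^4\operatorname{avg}_{B_r(x)}|\mathrm{Ric}|^2\le\Lambda r^{2\alpha}\qquad\text{for all }x\in M,\ 0<r\le1. \tag{M}
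$$
Put $\beta=\alpha/2$. The *harmonic radius* $\rho(x)$ is the supremum of the $r\le1$ for which there is a harmonic chart, centred at $x$ and parametrized by the Euclidean ball $\mathbb B_r$, in which $\sup|g-\delta|+r^\beta[g]_{C^\beta}\le\frac1{10}$. The function $\rho$ is positive and $2$-Lipschitz.

**Theorem A.** Suppose that $M^n$ satisfies (M) and $|B_1(p)|\ge v>0$. There is $C=C(n,\alpha,\Lambda,v)$ such that, for all $x\in B_1(p)$ and $r,s\in(0,1]$,
$$
\int_{B_r(x)}|\mathrm{Rm}|^2\le Cr^{n-4},\qquad |\{\rho\le s\}\cap B_r(x)|\le Cs^4r^{n-4}.
$$

**Corollary B.** Let $(X,p)$ be a pointed Gromov–Hausdorff limit of such manifolds. Outside a closed set $\mathcal S$, it is a manifold with a $C^{\alpha}\cap W^{2,2}$ Riemannian metric, and
$$
\mathcal H^n(B_s(\mathcal S)\cap B_1(p))\le Cs^4,\qquad \mathcal H^{n-4}(\mathcal S\cap B_1(p))\le C.
$$
At $\mathcal H^{n-4}$-almost every point of $\mathcal S$, some tangent cone is $\mathbb R^{n-4}\times\mathbb R^4/\Gamma$, with $\Gamma$ acting freely on $S^3$. If $n=3$, then $\mathcal S=\emptyset$.

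**Theorem C (Einstein–Dirac).** Fix $n\ge3$ and $\lambda,v>0$. Consider solutions of (ED), on arbitrary closed spin $n$-manifolds, with $|B_1(p)|\ge v$.

1. For $x\in B_1(p)$ and $r\le1$,
$$\int_{B_r(x)}\big(|\mathrm{Rm}|^2+|\mathrm{Ric}|^4+|\nabla\psi|^4+|\nabla^2\psi|^2\big)\le C(n,\lambda,v)\,r^{n-4}.$$
2. Every sequence of such solutions subconverges to a space $X$ as in Corollary B. On $X\setminus\mathcal S$, the metrics and spinors converge smoothly to a solution of (ED).
3. These conclusions apply to all solutions with $\int R\ge c>0$ and diameter at most $d_0$. For $n=3$ this class is compact in the smooth Cheeger–Gromov topology. For $n=4$ its limits have at most $C(\lambda,c,d_0)$ singular points, with tangent cones $\mathbb R^4/\Gamma$.

Let $r_{\mathrm{Rm}}(x)$ be the supremum of the $r$ such that $|\mathrm{Rm}|<r^{-2}$ on $B_r(x)$.

**Theorem D (Ricci flow).** Let $(M^n,g_t)_{t\in[-2,0]}$ be a Ricci flow with $|R|\le A$ and Perelman entropy $\nu[g_{-2},4]\ge-A$. On each time slice $t\in[-1,0]$, for all $x$ and all $r,s\in(0,1]$,
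$$
\int_{B_r(x)}|\mathrm{Rm}|^2\le C(n,A)r^{n-4},\qquad |\{r_{\mathrm{Rm}}\le s\}\cap B_r(x)|\le C(n,A)s^4r^{n-4}.
$$

Theorem D answers the question of [HZ]. That paper also bounds $\mathrm{Ric}$ in $L^4$ along the flow when $n\le7$; for $n\ge8$ we obtain only weak $L^4$.

If $n\ge4$, an $L^p$ Ricci bound with $p>n/2$, together with $|B_r(x)|\ge vr^n$ for all $x$ and $r\le1$, implies (M) by Hölder's inequality. In that setting Theorem A removes the additional hypotheses of [HZ]. The exponents $2$ and $4$ in Theorem A are sharp, as Kummer degenerations of $K3\times T^{n-4}$ show.

### Method

From [CJN] we take two ideas: entropy pinching at independent points controls the Hessian of a splitting map, and summable pinching keeps that map nondegenerate. Stopping at balls of small mass is in the spirit of [NV]. The use of slices in Section 5 comes from [CN].

The main new device is to run these arguments on the normalized curvature measure of a minimal counterexample. This measure has the upper density bound that the argument needs, and it concentrates where the entropy is pinched. We therefore need no neck decomposition, superconvexity estimate or pointwise curvature bound.

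In Sections 2 and 3, constants depend only on $n,\alpha,\Lambda$. We pass to subsequences without comment.

## 2. Heat kernel, entropy and blow-ups

### Quoted results

Let $P_t=e^{t\Delta}$ have kernel $H_t$, and put $\mathcal K(t)=\sup_x\int_0^tP_s|\mathrm{Ric}|(x)\,ds$. For a map $u$ into $\mathbb R^k$, write $G_u=(\langle\nabla u^a,\nabla u^b\rangle)_{a,b}$.

**(F1)** [Ca; CMT2, §2.2; CMT3]. Suppose $\mathcal K(T)\le1/(16n)$. At scales $r\le\sqrt T$, volume doubling and the $L^2$ Poincaré inequality hold. There are cutoffs $\chi$, supported in $B_r(x)$ and equal to $1$ on $B_{r/2}(x)$, with $r|\nabla\chi|+r^2|\Delta\chi|\le C$. For $t\le T$,
$$
C^{-1}e^{-Cd(x,y)^2/t}\le|B_{\sqrt t}(x)|\,H_t(x,y)\le Ce^{-d(x,y)^2/5t}.
$$
All these constants depend only on $n$.

**(F2)** [CMT3, §3.1]. If $V\ge0$ and $\sup_x\int_0^tP_sV(x)\,ds\le\delta$, then $\int V\phi^2\le2\delta\int(|\nabla\phi|^2+\phi^2/t)$.

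**(F3)** [CMT1–3]. Suppose $\mathcal K(t)\le Ct^{\alpha/2}$ for small $t$. Then $r^{-n}|B_r(x)|\le Cs^{-n}|B_s(x)|$ for $s\le r\le1$; in particular $|B_r(x)|\le Cr^n$. A noncollapsed pointed sequence with this bound subconverges to a space $X$, with the following properties.

* Volume converges to $\mathcal H^n$, and the heat kernels converge locally uniformly.
* Tangent cones of $X$ are metric cones.
* The points at which no tangent cone splits off $\mathbb R^{l+1}$ form a set of dimension at most $l$.
* The *singular* points, those with no Euclidean tangent cone, form a set of dimension at most $n-2$.
* If $\mathcal K(1)\to0$ along the sequence, then $(X,d,\mathcal H^n)$ is $\mathrm{RCD}(0,n)$.

**(F4)** [CMT1, Appendix; CMT2, Theorem 3.8]. In (F3), uniformly Lipschitz harmonic maps $u_j$ on balls subconverge to a harmonic map $u$. On smaller balls, $\int|G_{u_j}-G_0|\to\int|G_u-G_0|$ for each constant matrix $G_0$. Conversely, an $L$-Lipschitz harmonic map on $B_{2R}\subset X$ is, on $B_R$, such a limit of $C(n)L$-Lipschitz harmonic maps. We use this only when $\mathcal K(t)\to0$ for every $t$.

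**(F5)** [DG1, DG2, Gi, ABS]. Let $(X,d,\mathcal H^n)$ be $\mathrm{RCD}(0,n)$. The ratio $\mathcal H^n(B_r(y))/|\mathbb B_r|$ is nonincreasing in $r$. Its limits at $0$ and $\infty$ are the density $\theta(y)\le1$ and a number $\theta_\infty(X)$.

* If $\theta_\infty=1$, then $X=\mathbb R^n$.
* If $\theta(y)=\theta_\infty$, then $X$ is a cone with vertex $y$. We call this number the density of the cone.
* If $\theta_\infty>0$, every blow-down of $X$ is a cone of density $\theta_\infty$.
* A cone has the form $\mathbb R^l\times C(Y)$, where $C(Y)$ contains no line. Its set of vertices, the *spine*, is $\mathbb R^l\times\{o\}$.
* A harmonic map $u:X\to\mathbb R^k$ with $G_u=I$ is the projection of an isometric splitting $X=\mathbb R^k\times X'$.

### Consequences of (M)

The following continuity argument is modelled on [Ca].

**Lemma 2.1.** Under (M) there is $r_0>0$ such that (F1) holds with $T=r_0^2$. For $t\le r_0^2$ and $V\ge0$,
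$$
P_tV\le C\sup_y\operatorname{avg}_{B_{\sqrt t}(y)}V,\qquad P_t|\mathrm{Ric}|^2\le Ct^{\alpha-2},\qquad\mathcal K(t)\le Ct^{\alpha/2}. \tag{2.1}
$$

*Proof.* Let $T\le1$ be maximal with $\mathcal K(T)\le1/(16n)$. For $t\le T$, cover $M$ by balls of radius $\sqrt t$ with bounded overlap. Doubling implies at most exponential volume growth, so the Gaussian upper bound gives the first inequality. The other two follow from (M) and Cauchy–Schwarz. Since $T=1$ or $\mathcal K(T)=1/(16n)$, the third inequality gives $T\ge c$. ∎

Integrate Bochner's formula against a squared cutoff, and absorb the Ricci term using (F2). After decreasing $r_0$, this gives, for $r\le r_0$ and smooth $w$,
$$
\int_{B_r}|\nabla^2w|^2\le C\int_{B_{2r}}\big(|\Delta w|^2+r^{-2}|\nabla w|^2\big). \tag{2.2}
$$

Write $H_t(x,\cdot)=(4\pi t)^{-n/2}e^{-f}$, and let $N_t(x)=\int fH_t-n/2$ be the Nash entropy. For a large constant $C_1$, define
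$$
\mathcal N(x,r)=N_{r^2}(x)-C_1r^\alpha,\qquad a(x,r)=\mathcal N(x,r)-\mathcal N(x,2r).
$$
The Gaussian bounds give
$$
\big|\mathcal N(x,r)-\log(r^{-n}|B_r(x)|)\big|\le C\qquad(r\le r_0). \tag{2.3}
$$

**Lemma 2.2.** The function $\mathcal N(x,\cdot)$ is decreasing on $(0,r_0]$. For $r\le r_0/2$ there is $t\in[r^2,2r^2]$ such that $h_{x,r}:=2tf$ satisfies
$$
r^\alpha+r^{-n}\int_{B_{20r}(x)}|\nabla^2h_{x,r}-g|^2\le C\,a(x,r). \tag{2.4}
$$

*Proof.* Put $h=2tf$, $J(t)=\int|\nabla^2h-g|^2H_t$ and $W=\frac d{dt}(tN_t)$. Ni's entropy formula [Ni] reads
$$
-tW'=\tfrac12J+\tfrac12\int\mathrm{Ric}(\nabla h,\nabla h)H_t .
$$
Integration by parts gives
$$\int|\nabla f|^4H_t=\int\big(\Delta f\,|\nabla f|^2+2\nabla^2f(\nabla f,\nabla f)\big)H_t.$$
Hence $\int|\nabla f|^4H_t\le C\int|\nabla^2f|^2H_t$, and so $\int|\nabla h|^4H_t\le Ct^2(J+1)$. By (2.1) and Cauchy–Schwarz, the Ricci term has absolute value at most $Ct^{\alpha/2}(J+1)^{1/2}$.

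For large $C_1$, the function $\tilde W=W-C_1(1+\alpha/2)t^{\alpha/2}$ therefore satisfies $-t\tilde W'\ge J/4+t^{\alpha/2}$. Since $\mathcal N(x,r)=\int_0^1\tilde W(sr^2)\,ds$, monotonicity follows, and
$$
a(x,r)\ge\frac12\int_{r^2}^{2r^2}\Big(\frac{J}4+t^{\alpha/2}\Big)\frac{dt}t .
$$
Choose $t$ by the mean value theorem, and use $H_t\ge cr^{-n}$ on $B_{20r}(x)$. ∎

A *blow-up* is a pointed limit of $(M_j,r_j^{-2}g_j,x_j)$, where each $g_j$ satisfies (M), $r_j\to0$, and
$$\inf_{s>0}\liminf_j\mathcal N(x_j,sr_j)>-\infty.$$
By (F3) and (2.3), a blow-up is an $\mathrm{RCD}(0,n)$ space with $\theta_\infty>0$. By diagonal arguments, the following are again blow-ups: tangent cones of blow-ups or of the limits in Corollary B, blow-downs of blow-ups, and limits of blow-ups with $\theta_\infty$ bounded below.

After rescaling, $\rho,\mathcal N,a,h$ always denote the quantities of the original metric, expressed in the new unit of length.

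**Lemma 2.3.** Along a sequence converging to a blow-up $X$, the functions $\mathcal N(\cdot,t)$ converge locally uniformly to continuous functions $\mathcal N_X(\cdot,t)$. These are nonincreasing in $t$, and
$$\mathcal N_X(y,0+)=\log\theta(y),\qquad \mathcal N_X(y,\infty)=\log\theta_\infty(X).$$
If $X$ is a cone and $y_j$ converges to a vertex $y$, then $h_{y_j,1}$ subconverges locally uniformly to $\frac12d(y,\cdot)^2+\text{const}$.

*Proof.* Convergence follows from the convergence of heat kernels and the Gaussian bounds. At a vertex of a cone of density $\theta$, the heat kernel is $\theta^{-1}(4\pi t)^{-n/2}e^{-d^2/4t}$. This gives the last statement, and shows that the entropy at a vertex is identically $\log\theta$. Apply this to tangent cones and blow-downs. ∎

Continuity and monotonicity give the following, for $y_j\to y$:
$$
\log\theta(y)>\omega\ \Longrightarrow\ \mathcal N(\cdot,t)>\omega\text{ on }B_{2t}(y_j)\text{ for small }t\text{ and large }j. \tag{2.5}
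$$
The same proof gives (2.5) for the limits in Corollary B.

## 3. The harmonic radius

This section adapts Anderson's argument [An].

**Lemma 3.1.** Assume (M). Take a chart as in the definition of $\rho$, rescaled to $\mathbb B_1$. Then $\|g\|_{C^\alpha(\mathbb B_{1/2})}\le C$, and for $z\in\mathbb B_{1/2}$ and $s\le1/8$,
$$
\int_{\mathbb B_s(z)}\big(|\partial^2g|^2+|\partial g|^4+|\mathrm{Rm}|^2\big)\le Cs^{n-4+2\alpha}.
$$

*Proof.* In harmonic coordinates, $g^{ab}\partial_a\partial_bg=-2\mathrm{Ric}+\partial g*\partial g$. Put $\Psi(s)=s^{2-n/2}\|\partial^2g\|_{L^2(\mathbb B_s(z))}$. The oscillation of $g$ on $\mathbb B_s(z)$ is at most $s^\beta$, and $2\beta=\alpha$. The Gagliardo–Nirenberg inequality therefore gives
$$
s^{2-n/2}\|\partial g\|^2_{L^4(\mathbb B_s(z))}\le C(s^\beta\Psi(s)+s^\alpha).
$$
By (M), the same bound holds for $s^{2-n/2}\|L_zg\|_{L^2(\mathbb B_s(z))}$, where $L_z=g^{ab}(z)\partial_a\partial_b$.

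The interior $W^{2,2}$ estimate now gives $\Psi(s/2)\le C(s^\beta\Psi(s)+1)$ on every ball in the chart. The absorption lemma [LS], applied on small balls, yields $\|\partial^2g\|_{L^2(\mathbb B_{7/8})}\le C$.

Next write $g$ on $\mathbb B_s(z)$ as the Newtonian potential of $L_zg$ plus an $L_z$-harmonic function. For $\tau\le1/2$ this gives
$$
\Psi(\tau s)\le C\tau^2\Psi(s)+C_\tau(s^\beta\Psi(s)+s^\alpha).
$$
Fix $\tau$ small. For small $s$ we then have $\Psi(\tau s)\le\tau\Psi(s)+Cs^\alpha$. Since $\alpha<1$, iteration gives $\Psi(s)\le Cs^\alpha$, and the integral bounds follow.

The Poincaré inequality and a dyadic sum give $\operatorname{avg}_{\mathbb B_s(z)}|\partial g|\le Cs^{\alpha-1}$. Morrey's lemma gives the $C^\alpha$ bound. ∎

Thus, where $\rho$ is bounded below, metrics subconverge in $C^{\alpha'}$ for every $\alpha'<\alpha$, and weakly in $W^{2,2}$ in harmonic charts. In a blow-up, the limit metric there is a Hölder continuous weak solution of $\mathrm{Ric}=0$ in harmonic coordinates, and hence is smooth.

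**Lemma 3.2.** There is $\varepsilon_0>0$ such that, if $r\le\varepsilon_0$ and $\mathcal N(\cdot,r)\ge-\varepsilon_0$ on $B_r(x)$, then $\rho(x)\ge\varepsilon_0r$.

*Proof.* Take counterexamples $(x_j,r_j)$ with $\varepsilon_0=1/j$. Let $y_j\in B_{r_j}(x_j)$ minimize $\rho(y)/(r_j-d(y,x_j))$, and rescale so that $\rho(y_j)=1$. Then $\rho\ge1/2$ on balls about $y_j$ whose radii tend to infinity.

By monotonicity and Lemma 2.3, the limit is a blow-up with $\theta_\infty=1$. It is therefore $\mathbb R^n$, and the convergence is in $C^{\alpha'}$ for some $\alpha'>\beta$. Solve the Dirichlet problem on $\mathbb B_{10}$ for $g_j$, with the Euclidean coordinates as boundary values. By Schauder estimates in divergence form, the solutions converge to these coordinates in $C^{1,\alpha'}$. Hence $\rho(y_j)\ge2$ for large $j$, a contradiction. ∎

Combining Lemma 3.2 with Lemma 2.3 and (2.5), we obtain:

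**(R)** Let $y_j\to y\in X$. Then $y$ is singular if and only if $\rho(y_j)\to0$, and in that case $\theta(y)\le e^{-\varepsilon_0}$. The regular part of a blow-up is smooth and Ricci-flat. If a blow-up is $\mathbb R^n$, then $\rho(y_j)\to\infty$.

## 4. Propagation of splittings along a measure

### Models

Let $k$ be the largest dimension of the spine of a blow-up that is a cone other than $\mathbb R^n$. Put $k=-1$ if there is none. By (F3), $k\le n-2$. **In this section we assume $k\ge\max\{n-4,0\}$.** A *model* is such a cone whose spine has dimension $k$.

Let $\mathbb R^k\times C(Y)$ be a model of density $\theta$, and let $\pi$ be its projection to $\mathbb R^k$. A tangent cone at a point off the spine splits off $\mathbb R^{k+1}$, so it is Euclidean. Thus the singular set is exactly the spine, and $Y$ is a closed Einstein manifold of dimension $n-k-1\le3$. It is connected because $C(Y)$ contains no line. So $Y$ is a circle of length $2\pi\theta$ or a nontrivial spherical space form.

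Define $\gamma>0$ by $1+\gamma=\min\{2,1/\theta\}$. By separation of variables, the homogeneous harmonic functions of degree less than $1+\gamma$ are affine functions of $\pi$. Suppose that $o$ is a vertex, and that $w\in W^{1,2}(B_2(o))$ is harmonic and $L^2$-orthogonal to these affine functions. Expanding $w$ in homogeneous harmonic functions gives
$$
\operatorname{avg}_{B_t(o)}w^2\le(t/2)^{2+2\gamma}\operatorname{avg}_{B_2(o)}w^2\qquad(t\le2). \tag{4.1}
$$

### Setting

Suppose that rescaled manifolds $(M_j,x_j)$ converge, as a blow-up, to a model $X$ of density $\theta_*$. By (F4) there are harmonic maps $u=u_j:B_{30}(x_j)\to\mathbb R^k$ converging to $\pi$, with $|\nabla u|\le C(n)$. Bochner's formula and the cutoffs of (F1) give
$$
\int_{B_{10}(x_j)}\big(|G_u-I|+|\nabla^2u|^2\big)\to0. \tag{4.2}
$$
Fix such a cutoff $\chi$, supported in $B_8(x_j)$ and equal to $1$ on $B_4(x_j)$.

A *pair* $(y,r)$ consists of $y\in B_1(x_j)$ and a dyadic radius $r\in\{1,\frac12,\frac14,\dots\}$. Sums and suprema over radii are taken over these dyadic values. Using the operator norm, define
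$$
E(y,r)=r^{2-n}\int_{B_{4r}(y)}|\nabla^2u|^2,\qquad Q(y,r)=\big\|P_{r^2}\big(\chi(G_u-I)\big)(y)\big\|.
$$

To *zoom* along pairs $(y_j,t_j)$ means to take $y_j$ as base point, divide lengths by $t_j$, replace $u$ by $(u-u(y_j))/t_j$, and pass to a limit $Z$. For each $s>0$ we have $\mathcal N(y_j,st_j)\ge\mathcal N(y_j,s)\ge\log\theta_*-o(1)$. Hence $Z$ is a blow-up with $\theta_\infty(Z)\ge\theta_*$.

**Lemma 4.1.**

(a) Uniformly over pairs, $Q(y,r)\le C\sum_{t\ge r}E(y,t)+o(1)$.

(b) Suppose $\sup_{t\ge t_j}E(y_j,t)\to0$ and $Q(y_j,t_j)\le\frac12$. Then the zoom splits as $\mathbb R^k\times Z'$. Up to a constant, $u$ converges to the projection onto $\mathbb R^k$ followed by an invertible linear map. That map is orthogonal if $Q(y_j,t_j)\to0$.

*Proof.* (a) Put $q=\chi(G_u-I)$. Then $P_{r^2}q=P_1q-\int_{r^2}^1P_t\Delta q\,dt$, and $|\Delta G_u|\le C(|\nabla^2u|^2+|\mathrm{Ric}|)$. The term $P_1q$ and the terms containing derivatives of $\chi$ are $o(1)$, by (4.2) and the Gaussian bound. The Ricci term is $o(1)$ by (2.1). For the Hessian term, use
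$$\int_{r^2}^1H_t(y,z)\,dt\le C\max\{r,d(y,z)\}^{2-n}$$
and sum over dyadic annuli.

(b) If $t_j$ is bounded below, this follows from $u\to\pi$. Suppose $t_j\to0$. In the zoom, $\nabla^2u\to0$ in $L^2$ on every bounded ball. By the Poincaré inequality, $G_u$ converges in $L^1_{\rm loc}$ to a constant matrix $G_0$. Since $q$ is bounded, the Gaussian bound gives $\|G_0-I\|=\lim Q(y_j,t_j)$. Apply (F4) and (F5) to $G_0^{-1/2}u$. ∎

Now fix $\varepsilon>0$. Suppose we are given measures $\nu_j$ such that
$$\nu_j(B_t(z))\le C_0t^k\qquad(z\in B_3(x_j),\ 0<t\le3),$$
Borel sets $F_j\subset B_1(x_j)$, and Borel functions $\sigma:F_j\to\{1,\frac12,\dots\}$. Call a pair $(y,r)$ *active* if $y\in F_j$ and $r>\sigma(y)$. Assume:

* **(H1)** Every active pair satisfies $\nu_j(B_r(y))\ge\varepsilon r^k$.
* **(H2)** Every zoom along active pairs $(y_j,t_j)$ is a model of density $\theta_*$. Every weak limit of $t_j^{-k}\nu_j|_{B_{t_j}(y_j)}$ is supported on its spine.

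**Proposition 4.2.** There are sets $F_j'\subset F_j$ with $\nu_j(F_j\setminus F_j')\to0$ such that:

(i) $\sup\{Q(y,r):y\in F'_j,\ r\ge\sigma(y)\}\to0$.

(ii) For every sequence $\kappa_j\to0$ and all large $j$,
$$
\nu_j\big\{y\in F'_j:\ \nu_j(B_{\sigma(y)}(y))<\varepsilon\sigma(y)^k,\ \ \rho(y)\le\kappa_j\sigma(y)\big\}\le C(n)\,\varepsilon .
$$

*Proof.* **Step 1: the pinching is summable.** There are $\delta_j\to0$ such that all active pairs satisfy
$$
\nu_j\{z\in B_r(y):\mathcal N(z,r)>\log\theta_*+\delta_j\}\le\delta_jr^k .
$$
Otherwise, in some zoom $Z$, the limit measure would charge $\{\mathcal N_Z(\cdot,1)\ge\log\theta_*+\delta\}$ for some $\delta>0$. This set misses the spine, contrary to (H2).

Put $a^*(z,r)=a(z,r)$ if $\mathcal N(z,r)\le\log\theta_*+\delta_j$, and $a^*(z,r)=0$ otherwise. The sum over $r$ telescopes, and $\mathcal N(z,2)\ge\log\theta_*-o(1)$. Therefore
$$
\sup_{z\in B_2(x_j)}\sum_ra^*(z,r)\to0. \tag{4.3}
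$$
Define
$$b(y,r)=r^{-k}\int_{B_r(y)}a^*(z,r)\,d\nu_j(z).$$
Then $b\to0$ uniformly. Fubini's theorem and the upper density bound give
$$
\int_{B_1(x_j)}\sum_rb(y,r)\,d\nu_j(y)\le C_0\int_{B_2(x_j)}\sum_ra^*(z,r)\,d\nu_j(z)\to0. \tag{4.4}
$$

Consider a zoom along active pairs, and write $b_j=b(y_j,t_j)$. The limit measure is nonzero and lives on the spine. It gives mass at most $Ct^k$ to balls of radius $t$, so it vanishes on proper affine subspaces of the spine. Its support therefore contains $k+1$ affinely independent points.

Take small balls about these points. After discarding mass $o(1)$, the points of the corresponding balls in $M_j$ lie within $o(1)$ of the spine and satisfy $a^*=a$ at scale $t_j$. Each ball retains a definite mass, so it contains such a point with $a\le C'b_j$.

Lemmas 2.2 and 2.3 now give functions $h_0,\dots,h_k$ and affinely independent vertices $z_0,\dots,z_k$ such that, in the zoomed metrics,
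$$
h_i\to\tfrac12d(z_i,\cdot)^2+c_i\ \text{ locally uniformly},\qquad \int_{B_{10}(y_j)}\Big(|\mathrm{Ric}|^2+\sum_i|\nabla^2h_i-g|^2\Big)\le C'b_j . \tag{4.5}
$$
The Ricci term is controlled by (M) and the term $r^\alpha$ in (2.4). The constant $C'$ may depend on the sequence, but not on $j$.

**Step 2: the Hessian decays.** We claim that there are a dyadic $\tau<1/12$ and $C_2<\infty$ such that, for large $j$,
$$
E(y,\tau r)\le\tfrac12E(y,r)+C_2\,b(y,r)\qquad\text{whenever }r\le1\text{ and }(y,\tau r)\text{ is active}. \tag{4.6}
$$
In this step, $C$ depends only on $n,\alpha,\Lambda,\theta_*$.

Suppose that, for a given $\tau$, no $C_2$ works. Zoom along pairs $(y_j,t_j)$ violating (4.6) with constants tending to infinity. Put $e_j=E(y_j,t_j)$. Since $E(y_j,\tau t_j)\le\tau^{2-n}e_j$, we have $e_j>0$ and $b_j=o(e_j)$. By (H1) at scale $\tau t_j$ and (H2), some vertex $o$ lies within distance $\tau$ of $\lim y_j$. Choose $o_j\to o$, and write $B_t=B_t(o_j)$.

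Subtract from each component of $u$ its $L^2(B_2)$-projection onto the span of $1,h_1-h_0,\dots,h_k-h_0$. Divide by $\sqrt{e_j}$, and call the result $w_j$. The spanning functions converge uniformly to a basis of the affine functions of $\pi$, so the coefficients of the projection are bounded. By (4.5) and $b_j=o(e_j)$,
$$
\limsup_j\|\nabla^2w_j\|_{L^2(B_2)}\le1,\qquad\|\Delta w_j\|_{L^2(B_2)}\to0 .
$$

Put $m_j=\max\{1,\|\nabla w_j\|_{L^2(B_2)}\}$ and $\hat w_j=w_j/m_j$. These maps have mean zero, so by the Sobolev–Poincaré inequality they are bounded in $L^q(B_2)$ for some $q>2$. They converge weakly in $W^{1,2}_{\rm loc}$ on the regular part, and hence strongly in $L^2(B_2)$.

The limit has finite energy, is harmonic off the spine, and is orthogonal to the affine functions of $\pi$. The spine has zero capacity, so (4.1) applies. Together with Caccioppoli's inequality and (2.2), it gives
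$$
\limsup_j\ t^{-n}\int_{B_t}\big(|\nabla\hat w_j|^2+t^2|\nabla^2\hat w_j|^2\big)\le Ct^{2\gamma}\qquad(0<t\le\tfrac12). \tag{4.7}
$$
The Poincaré inequality for the function $|\nabla\hat w_j|$ on $B_2$ now yields
$$\|\nabla\hat w_j\|^2_{L^2(B_2)}\le Ct^{2\gamma}+Ct^{-n}m_j^{-2}+o(1).$$
The left side equals $1$ whenever $m_j>1$. Fixing a small $t$, we find $\limsup m_j\le C$.

Since $B_{4\tau}(y_j)\subset B_{6\tau}$, (4.7) gives $\limsup E(y_j,\tau t_j)/e_j\le C\tau^{2\gamma}$. If $\tau$ was chosen with $C\tau^{2\gamma}<1/2$, this is a contradiction. This proves (4.6).

**Step 3: proof of (i).** By (4.4) and Chebyshev's inequality, there are sets $F'_j\subset F_j$ with $\nu_j(F_j\setminus F'_j)\to0$ on which $\sum_rb(y,r)\to0$ uniformly.

Sum (4.6) over $r$ and absorb the terms $\frac12E$. The finitely many terms $E(y,r)$ with $r>\tau$ tend to zero by (4.2). Also $E(y,\sigma(y))\le2^{n-2}E(y,2\sigma(y))$ if $\sigma(y)<1$. Hence
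$$
\sup_{y\in F'_j}\ \sum_{r\ge\sigma(y)}E(y,r)\to0. \tag{4.8}
$$
Lemma 4.1(a) gives (i).

**Step 4: proof of (ii).** By Vitali's lemma, the set in (ii) is covered by balls $B_{\sigma_i}(y_i)$ centred in it, where $\sigma_i=\sigma(y_i)$ and the balls $B_{\sigma_i/5}(y_i)$ are disjoint. For two distinct centres, $d:=d(y_i,y_l)\ge(\sigma_i+\sigma_l)/5$. We claim that, for large $j$, always $|u(y_i)-u(y_l)|\ge d/2$.

Take a sequence of violations. If $d\to0$, zoom at $y_i$ with a dyadic scale in $[10d,20d)$; these pairs are active. If $d$ is bounded below, use $X$ itself. In both cases the limit is a model. By (4.8), (i) and Lemma 4.1(b), $u$ converges to $\pi$ up to an isometry of $\mathbb R^k$. Both centres have $\rho\le5\kappa_jd$, so by (R) they converge to the spine. Thus $|u(y_i)-u(y_l)|/d\to1$, a contradiction.

It follows that the Euclidean balls of radii $\sigma_i/10$ about the points $u(y_i)$ are disjoint. They lie in a ball of radius $C(n)$, so $\sum\sigma_i^k\le C(n)$. (If $k=0$, the claim says that there is at most one centre.) Since $\nu_j(B_{\sigma_i}(y_i))<\varepsilon\sigma_i^k$, (ii) follows. ∎

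**Proposition 4.3.** Assume in addition that $k=n-4$, and fix $\kappa>0$. There is $C_3$ such that, for all large $j$ and all $s>0$,
$$
\int_{\{y\in F_j:\ \rho(y)\ge\kappa\sigma(y)\}}\big(|\mathrm{Rm}|^2+s^{-4}\mathbf 1_{\{\rho\le s\}}\big)\le C_3 .
$$

*Proof.* We first show that, for some $C_4$ and all large $j$, every active pair satisfies
$$
\int_{B_r(y)\cap\{\rho\ge\kappa r/2\}}|\mathrm{Rm}|^2\le C_4\,r^k\,b(y,r). \tag{4.9}
$$
If not, zoom along violating pairs with constants tending to infinity. By (R), the domains of integration converge into a compact subset of the regular part. It therefore suffices to prove $\int|\mathrm{Rm}|^2=O(b_j)$ on a small neighbourhood of each point of this compact set. Constants below may depend on the sequence and the point.

On a small harmonic coordinate ball about the point, solve $\Delta\tilde h_i=n$ with boundary values $h_i$, where $h_i$ is as in (4.5). The energy estimate gives $\|\tilde h_i-h_i\|_{W^{1,2}}^2=O(b_j)$. By (2.2), on a smaller ball $U$ the tensors $S_i=\nabla^2\tilde h_i-g$ satisfy $\int_U|S_i|^2=O(b_j)$.

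By Schauder estimates in divergence form, $\tilde h_i\to\frac12d(z_i,\cdot)^2+c_i$ in $C^1(U)$. Off the spine, the gradients of these $n-3$ limit functions are linearly independent. An algebraic curvature tensor that annihilates $n-3$ independent vectors and has zero Ricci tensor must vanish, since in dimension three Ricci determines curvature. Moreover, $\mathrm{Rm}(\cdot,\cdot)\nabla\tilde h_i$ is an antisymmetrization of $\nabla S_i$. Hence on $U$,
$$
|\mathrm{Rm}|\le C\Big(|\mathrm{Ric}|+\sum_i|\nabla S_i|\Big). \tag{4.10}
$$

The function $\Delta\tilde h_i$ is constant, and the Lichnerowicz Laplacian annihilates $g$. Commuting derivatives therefore gives
$$\Delta S_i=\mathrm{Rm}*S_i+\nabla\mathrm{Ric}*\nabla\tilde h_i .$$
Pair this with $\phi^2S_i$, where $\phi$ is a cutoff in $U$, and integrate by parts to remove the derivative from $\mathrm{Ric}$. Using $|\nabla\tilde h_i|\le C$ and $\nabla^2\tilde h_i=g+S_i$, we get
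$$
\int\phi^2|\nabla S_i|^2\le C\int_U\big(|S_i|^2+|\mathrm{Ric}|^2\big)+C\int\phi^2|\mathrm{Rm}||S_i|^2 .
$$
By Lemma 3.1, the function $V=|\mathrm{Rm}|\mathbf 1_U$ has averages at most $Cs^{\alpha-2}$ on balls of small radius $s$. By (2.1) and (F2), for every $\eta>0$ the last integral is at most
$$\eta\int|\nabla(\phi S_i)|^2+C_\eta\int\phi^2|S_i|^2.$$
Absorbing the gradient term gives $\int\phi^2|\nabla S_i|^2=O(b_j)$. With (4.10) and (4.5), this proves (4.9).

For each dyadic $r\le1$, cover $\{\sigma=r/2\}$ by balls of radius $r$, centred in this set, with bounded overlap. These balls correspond to active pairs. By (4.9) and (4.3),
$$
\int_{\{\sigma<1,\ \rho\ge\kappa\sigma\}}|\mathrm{Rm}|^2\le C\int_{B_2(x_j)}\sum_ra^*(z,r)\,d\nu_j(z)\to0 .
$$
On $\{\sigma=1,\ \rho\ge\kappa\}$, the curvature integral is bounded by Lemma 3.1.

Finally, by (H1) the cover at scale $r$ has at most $C\varepsilon^{-1}r^{-k}$ balls. Hence $|\{\sigma\le t\}|\le C\varepsilon^{-1}t^4$ for all $t>0$. Since $\kappa\sigma\le\rho\le s$ implies $\sigma\le s/\kappa$, the second term contributes at most $C\varepsilon^{-1}\kappa^{-4}$. ∎

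## 5. There are no singularities of codimension less than four

**Proposition 5.1.** We have $k\le n-4$.

*Proof.* **Suppose $k=n-2$.** By (R), models have density at most $e^{-\varepsilon_0}$. Limits of blow-ups are blow-ups, so there is a model $X$ of maximal density $\theta_*$. Take the setting of Section 4, with $x_j$ converging to a vertex at which $\pi=0$.

We use the following observation, in $X$ or in a zoom that is a model. Suppose $u$ converges to a map $u_\infty$ that is an invertible affine function of $\pi$.

**(∗)** If $o$ is a vertex and $\zeta_j\to u_\infty(o)$, there are points $z_j\to o$ with $u(z_j)=\zeta_j$. By (R), $\rho(z_j)\to0$.

To prove (∗), take a small $k$-disc in the regular part, parallel to the spine and close to $o$, and transplant it to $M_j$. By degree theory, $u$ takes the value $\zeta_j$ on it for large $j$. Then let the disc shrink to $o$ slowly.

For $|\zeta|\le\frac12$, minimize $\rho$ on $u^{-1}(\zeta)\cap\bar B_5(x_j)$. Let $Y_j$ be the set of all minimizers, as $\zeta$ varies. By (∗), these slices are nonempty for large $j$, and $\sup_{Y_j}\rho\to0$. So $Y_j$ approaches the spine, and $Y_j\subset B_1(x_j)$.

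Choose a minimizer in each slice in a Borel way. Let $\nu_j$ be the push-forward of Lebesgue measure under this choice. Its total mass is $c(n)>0$, and $\nu_j(B_t(z))\le C(n)t^k$ because $u$ is Lipschitz.

Put $F_j=\{y\in Y_j:\sup_rE(y,r)\le\eta_j\}$. Since $k=n-2$, Vitali's lemma gives
$$\nu_j(Y_j\setminus F_j)\le C\eta_j^{-1}\int_{B_5(x_j)}|\nabla^2u|^2.$$
By (4.2), we can choose $\eta_j\to0$ so that this tends to zero. For $y\in F_j$, let $\sigma(y)$ be the largest dyadic $r\le1$ at which one of the following holds:
$$
\nu_j(B_r(y))<\varepsilon r^k,\qquad Q(y,r)>\tfrac12,\qquad\rho(y)\ge r. \tag{5.1}
$$
Then (H1) holds by definition.

To check (H2), let $Z$ be a zoom along active pairs. By Lemma 4.1(b), $Z=\mathbb R^{n-2}\times Z'$. Since $\rho(y_j)<t_j$, (R) shows that $Z\ne\mathbb R^n$. If $Z$ had no singular point, then $Z'$ would be a complete flat surface of quadratic area growth, hence a plane.

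So $Z$ has a singular point $z$. Its tangent cones are models, and therefore $\theta(z)\le\theta_*\le\theta_\infty(Z)$. By (F5), $Z$ is itself a model of density $\theta_*$.

Moreover, $\rho=o(t_j)$ on $Y_j\cap B_{t_j}(y_j)$. If $t_j\to0$, this follows from (∗) and minimality in each slice. Otherwise it follows from $\sup_{Y_j}\rho\to0$. By (R), this proves (H2).

Apply the last estimate to the active pairs $(y,2\sigma(y))$, and use $\sup_{Y_j}\rho\to0$ when $\sigma(y)=1$. This shows that $\rho\le\kappa_j\sigma$ on $F_j$ for some $\kappa_j\to0$.

So, for large $j$, the third alternative in (5.1) does not hold at $r=\sigma(y)$. By Proposition 4.2(i), neither does the second when $y\in F'_j$. Proposition 4.2(ii) then gives $c(n)\le C(n)\varepsilon+o(1)$, which is false for small $\varepsilon$.

**Suppose $k=n-3$.** We argue as in [CN]. The model is $\mathbb R^{n-3}\times C(\mathbb{RP}^2)$. Let $\ell$ be the distance to its spine, and let $x_j$ converge to the vertex with $\pi=0$. A neighbourhood of $\Omega=\{|\pi|\le2,\ \frac12\le\ell\le2\}$ embeds in $M_j$ for large $j$.

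A partition of unity gives smooth maps $(\pi_j,\ell_j)$ on $B_{10}(x_j)$ that converge uniformly to $(\pi,\ell)$ and agree with it on the image of $\Omega$. Let $\zeta$ be a regular value of $\pi_j$ with $|\zeta|<1$. Then $\{\pi_j=\zeta,\ \ell_j\le1\}$ is a compact $3$-manifold with boundary $\mathbb{RP}^2$. This is impossible, because $\mathbb{RP}^2$ has odd Euler characteristic. ∎

## 6. Proofs of Theorem A and Corollary B

Under the hypotheses of Theorem A, doubling, (F3) and (2.3) give
$$
\mathcal N(\cdot,r)\ge-C(n,\alpha,\Lambda,v)\quad\text{on }B_4(p),\qquad r\le r_0. \tag{6.1}
$$

**The case $n=3$.** By Proposition 5.1, every blow-down of a blow-up is $\mathbb R^3$. Hence every blow-up is $\mathbb R^3$. If $\rho(x_j)\to0$ with $x_j\in B_2(p_j)$, blowing up at scale $\rho(x_j)$ contradicts (R). So $\rho\ge c$ on $B_2(p)$, and Lemma 3.1 gives the theorem.

**The case $n\ge4$.** For $s>0$, put
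$$
\mu^s=\big(|\mathrm{Rm}|^2+s^{-4}\mathbf 1_{\{\rho\le s\}}\big)\,d\mathrm{vol},\qquad\Theta(x,r)=r^{4-n}\mu^s(B_r(x)).
$$
The ratio $\Theta$ is scale invariant when $s$ is scaled as a length.

Call $\omega<0$ *good* if there are $r_\omega,C_\omega>0$ with the following property. For every $M$ satisfying (M), every $s$ and $x$, and every $r\le r_\omega$,
$$\mathcal N(\cdot,r)\ge\omega\text{ on }B_{2r}(x)\quad\Longrightarrow\quad\Theta(x,r)\le C_\omega .$$
By Lemmas 3.1 and 3.2, $-\varepsilon_0$ is good. By (6.1) and a covering argument, it suffices to show that every $\omega<0$ is good. Suppose instead that the infimum $\omega_*$ of the good numbers is finite, and put $\theta_*=e^{\omega_*}<1$.

*Choice of a counterexample.* Since $\omega_*-1/j$ is not good, there are $M_j,s_j,p_j$ and $R_j\to0$ with
$$\mathcal N(\cdot,R_j)\ge\omega_*-1/j\ \text{ on }B_{2R_j}(p_j),\qquad\Theta(p_j,R_j)\to\infty.$$
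By covering, there are balls centred in $B_{R_j}(p_j)$, of radii $o(R_j)$, on which $\Theta$ still tends to infinity.

Start from such a ball. As long as possible, replace the current ball $B_r(x)$ by a ball $B_t(y)$ with $y\in B_{10r}(x)$, $t\le r/2$ and $\Theta(y,t)>2\Theta(x,r)$. The process stops, because $\Theta$ is bounded on the smooth manifold $M_j$. The centre moves a total distance $o(R_j)$. Let $B_{r_j}(x_j)$ be the final ball, so that $\Theta_j:=\Theta(x_j,r_j)\to\infty$.

Rescale so that $r_j=1$, and put $\nu_j=\mu^{s_j}/\Theta_j$. The stopping rule and doubling give
$$
\nu_j(B_1(x_j))=1,\qquad\nu_j(B_t(z))\le C_0t^{n-4}\quad(z\in B_3(x_j),\ t\le3).
$$
By monotonicity of $\mathcal N$, every zoom $Z$ is a blow-up with $\theta_\infty(Z)\ge\theta_*$.

*Balls of definite mass converge to models.* Fix $\varepsilon\in(0,1)$, and zoom along pairs with $\nu_j(B_{t_j}(y_j))\ge\varepsilon t_j^{n-4}$. Let $\nu\ne0$ be a limit of $t_j^{4-n}\nu_j|_{B_{t_j}(y_j)}$.

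Suppose $z\in Z$ has $\theta(z)>\theta_*$. Choose a good $\omega<\log\theta(z)$. By (2.5), for small $t$,
$$\nu(B_t(z))\le\liminf_j C_\omega t^{n-4}/\Theta_j=0.$$
So every $z\in\operatorname{supp}\nu$ satisfies $\theta(z)\le\theta_*\le\theta_\infty(Z)$. By (F5), $Z$ is a cone of density $\theta_*$, and $\nu$ is supported on its spine.

Since $\nu(B_t(z))\le Ct^{n-4}$, the spine has dimension at least $n-4$. By Proposition 5.1, $k=n-4$ and $Z$ is a model. This applies in particular to the pairs $(x_j,1)$, so we are in the setting of Section 4.

*Conclusion.* Let $F_j=B_1(x_j)$. Let $\sigma(y)$ be the largest dyadic $r\le1$ with $\nu_j(B_r(y))<\varepsilon r^{n-4}$. It exists because $\nu_j(B_r(y))=O(r^n)$ for fixed $j$. Then (H1) holds by definition, and we have just verified (H2).

For each fixed $\kappa>0$, Proposition 4.3 gives
$$\nu_j\{y\in F_j:\rho(y)\ge\kappa\sigma(y)\}\le C_3/\Theta_j\to0.$$
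The left side therefore still tends to zero for some sequence $\kappa=\kappa_j\to0$. By Proposition 4.2, the rest of $F_j$ has measure at most $C(n)\varepsilon+o(1)$. Thus
$$1=\nu_j(B_1(x_j))\le C(n)\varepsilon+o(1),$$
which is false for small $\varepsilon$. This proves Theorem A. ∎

*Proof of Corollary B.* The harmonic radii subconverge to a $2$-Lipschitz function $\rho_\infty$. By (R), its zero set is the singular set $\mathcal S$. Lemma 3.1 describes the complement.

On $B_s(\mathcal S)$ we have $\rho_\infty<2s$. Theorem A and volume convergence therefore give the bound $Cs^4$, and by covering it also holds on $B_2(p)$. Balls of radius $s$ have volume at least $cs^n$, so $\mathcal S\cap B_1(p)$ is covered by $Cs^{4-n}$ of them. This bounds $\mathcal H^{n-4}(\mathcal S\cap B_1(p))$. Since any base point can be used, it also shows that $\mathcal S=\emptyset$ if $n=3$.

If $n=4$, every tangent cone at a singular point is a model, by Proposition 5.1. If $n>4$, then by (F3) every point of $\mathcal S$ outside a set of dimension at most $n-5$ has a tangent cone that splits off $\mathbb R^{n-4}$. That cone is a model, and so has the stated form. ∎

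## 7. Applications

### Proof of Theorem C

*Condition (M).* Tracing (ED) gives $R=\lambda|\psi|^2/(n-2)$ and $\mathrm{Ric}=T-\frac{\operatorname{tr}T}{n-2}g$. The Lichnerowicz formula gives $\Delta\psi=(R/4-\lambda^2)\psi$, and hence
$$
\tfrac12\Delta|\psi|^2=|\nabla\psi|^2+(R/4-\lambda^2)|\psi|^2. \tag{7.1}
$$
As in [MM], the maximum principle yields $0\le R\le4\lambda^2$. Thus $|\psi|+|\Delta\psi|\le C$ and $|\mathrm{Ric}|\le C|\nabla\psi|$, with $C=C(n,\lambda)$.

Apply $P_s$ to (7.1) and integrate in $s$. For $t\le1$,
$$
\int_0^tP_s|\nabla\psi|^2\,ds\le\tfrac12\big(P_t|\psi|^2-|\psi|^2\big)+Ct\le C .
$$
By Cauchy–Schwarz, $\mathcal K(t)\le C\sqrt t$. So (F1) gives uniform doubling at small scales, and hence at all bounded scales.

Testing (7.1) against a squared Lipschitz cutoff now gives
$$
\operatorname{avg}_{B_r(x)}|\nabla\psi|^2\le Cr^{-2}\qquad(r\le2). \tag{7.2}
$$
Therefore (M) holds with $\alpha=\frac12$ and $\Lambda=\Lambda(n,\lambda)$.

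*Part 1.* Theorem A bounds $\int|\mathrm{Rm}|^2$ on $B_{2r}(x)$, after a covering. Let $\phi$ be a cutoff supported in this ball and equal to $1$ on $B_r(x)$.

The spinor-valued one-form $\nabla\psi$ has bounded divergence, and its exterior derivative is $\mathrm{Rm}*\psi$. The integrated Weitzenböck formula and (7.2) give
$$
\int\phi^4|\nabla^2\psi|^2\le Cr^{n-4}+C\int\phi^4|\mathrm{Rm}||\nabla\psi|^2 .
$$
Integrating by parts, and using $|\psi|\le C$ and (7.2), also gives
$$
\int\phi^4|\nabla\psi|^4\le C\int\phi^4|\nabla^2\psi|^2+Cr^{n-4}.
$$
By Young's inequality and Theorem A, both left sides are at most $Cr^{n-4}$. Since $|\mathrm{Ric}|\le C|\nabla\psi|$, part 1 follows.

*Part 2.* We claim that $\rho|\nabla\psi|\le C$. Otherwise there are solutions on which the maximum of $\rho|\nabla\psi|$, attained at $x_j$, tends to infinity. Rescale by the length $r_j=|\nabla\psi(x_j)|^{-1}$, which is $o(\rho(x_j))$.

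Since $\rho$ is Lipschitz, we then have $|\nabla\psi|\le2$ and $|\mathrm{Ric}|\le Cr_j$ on balls whose radii tend to infinity. The harmonic radius tends to infinity as well. By [An], the metrics converge to $\mathbb R^n$ in $C^{1,\beta}$. By Schauder estimates for $D\psi=r_j\lambda\psi$, the spinors converge in $C^1$ to a bounded harmonic spinor on $\mathbb R^n$ with $|\nabla\psi(0)|=1$. This contradicts Liouville's theorem.

So where $\rho$ is bounded below, $\mathrm{Ric}$ is bounded, and $g$ is bounded in $C^{1,\beta}$ in harmonic coordinates. If $g$ is bounded in $C^{m,\beta}$ with $m\ge1$, the Dirac equation bounds $\psi$ in $C^{m,\beta}$. Then (ED) bounds $\mathrm{Ric}$ in $C^{m-1,\beta}$, and hence $g$ in $C^{m+1,\beta}$. This gives local bounds of all orders.

Each member of a compact smooth exhaustion of $X\setminus\mathcal S$ has only finitely many orientations and spin structures. A diagonal argument therefore gives a spin structure on $X\setminus\mathcal S$ and smooth convergence to a solution.

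*Part 3.* We have $c\le\int R\le4\lambda^2|M|$. Doubling and the diameter bound give $|B_1(x)|\ge v(n,\lambda,c,d_0)$ for all $x$, and they bound the number of unit balls needed to cover $M$. The remaining statements follow from part 2 and Corollary B. ∎

### Proof of Theorem D

We use four known facts. They hold on time slices $t\in[-1,0]$ and for $r\le1$, with constants depending only on $n$ and $A$.

1. $|B_r(x)|\ge vr^n$. This is Perelman's noncollapsing theorem; see [Ba, §3].
2. $|\mathrm{Ric}|\le C(1+r_{\mathrm{Rm}}^{-1})$. This is [BZ, Lemma 6.1], going back to [Wa], combined with backward pseudolocality [BZ, Theorem 1.5].
3. $\int_{B_r(x)}r_{\mathrm{Rm}}^{-2}\le Cr^{n-2}$ [Ba, Theorem 1.7].
4. There is $\delta>0$ such that $r\le\delta$ and $|B_r(x)|\ge(1-\delta)|\mathbb B_r|$ imply $r_{\mathrm{Rm}}(x)\ge\delta r$ [Ba, Theorem 1.4 and §5].

The first three give $\operatorname{avg}_{B_r(x)}|\mathrm{Ric}|^2\le Cr^{-2}$. So each time slice satisfies (M) with $\alpha=\frac12$, and Theorem A gives the $L^2$ bound.

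By the definition of $\rho$, the ball $B_{c\rho(x)}(x)$ has almost Euclidean volume when $c$ is small. The fourth fact then gives $r_{\mathrm{Rm}}\ge c'\rho$. The second estimate of Theorem A completes the proof. ∎
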